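\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\BB}{\mathbb B}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\ddc}{dd^c}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\cA}{\mathcal A}
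\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ba}{\mathbf a}

\title{Large entropy rules out phase transitions on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an arbitrary holomorphic endomorphism of $\PP^k(\C)$ of algebraic degree $d\ge2$ has no phase transition above the entropy level $(k-1)\log d$. If all equilibrium states of a H\"older continuous weight have entropy above this level, then there is only one. It is exponentially mixing, it is the Monge--Amp\`ere measure of a H\"older continuous function, and the pressure is real-analytic near the weight. The level is sharp. We obtain the same conclusions for small multiples of the logarithm of the Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a holomorphic self-map of the complex projective space $\PP^k$, $k\ge1$, whose algebraic degree $d$ is at least two. We denote by $\mu_F$ its measure of maximal entropy $k\log d$ and by $J$ the support of $\mu_F$; see \cite{BrD01,DS10}. We set
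$$b:=(k-1)\log d.$$
The \emph{pressure} of a continuous weight $\phi\colon\PP^k\to\R$ is $P(\phi):=\sup_\nu(h_\nu+\int\phi\,d\nu)$, where $\nu$ runs over the invariant probability measures and $h_\nu$ is the entropy. A measure attaining the supremum is an \emph{equilibrium state}. Such measures exist because entropy is upper semicontinuous \cite{New89}. The basic problem of the thermodynamic formalism is to decide when the equilibrium state is unique, mixes exponentially fast, and has an analytic pressure function.

For $k=1$ and H\"older continuous weights, the theory is well developed under the condition $P(\phi)>\max\phi$, for every rational map \cite{Prz90,DU91,Hay99}. Up to replacing $\phi$ by a Birkhoff average, this condition says that all equilibrium states have positive entropy; see \cite{IR12}.

For $k\ge2$, Urba\'nski and Zdunik \cite{UZ13} proved uniqueness when the oscillation of $\phi$ is smaller than a constant $\kappa_F\le\log d$, which depends on the periodic subvarieties of the critical set. Exponential mixing and analyticity were obtained in that setting in \cite{SUZ14}. Bianchi and Dinh \cite{BD23,BD24} proved uniqueness and a spectral gap for weights of oscillation smaller than $\log d$, including weights less regular than H\"older. They assume that the local degrees of the iterates of $F$ grow subexponentially. This holds for generic maps, but fails as soon as there is a periodic critical point, and in particular for all polynomial maps.

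To our knowledge, it has remained open whether the hypotheses on $F$ can be dropped, and whether the bound on the oscillation can be replaced by an entropy condition as in dimension one. We answer both questions affirmatively.

\subsection{Equilibrium states of large entropy}
We denote by $\omega$ the Fubini--Study form of total volume one.

\begin{theorem}\label{thm:main}
Let $\phi\colon\PP^k\to\R$ be H\"older continuous. At most one ergodic equilibrium state of $\phi$ has entropy greater than $b$. If every equilibrium state of $\phi$ has entropy greater than $b$, then $\phi$ has a unique equilibrium state $\mu$, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item For every $0<\alpha\le1$ there are $C,c>0$ such that
$$\Big|\int\chi\cdot(\psi\circ F^n)\,d\mu-\int\chi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-cn}\|\chi\|_{C^\alpha}\|\psi\|_{L^\infty(\mu)}$$
for all $\chi,\psi$ and $n\ge0$. H\"older continuous observables satisfy the central limit theorem, possibly with variance zero.
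\item We have $\mu=(\omega+\ddc u)^k$ for a H\"older continuous $\omega$-plurisubharmonic function $u$.
\item For all H\"older continuous $\phi_1,\dots,\phi_l$, the function $z\mapsto P(\phi+\sum z_i\phi_i)$ is real-analytic near $0\in\R^l$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The conclusions of Theorem \ref{thm:main} hold for every H\"older continuous weight with $P(\phi)>\max\phi+b$. In particular, they hold whenever $\max\phi-\min\phi<\log d$.
\end{corollary}

In both conditions, uniqueness and analyticity can fail in the case of equality; see Proposition \ref{prop:sharp}. Property (b) does not follow from large entropy alone. Bianchi and He proved that an ergodic measure of entropy greater than $b$ has this regularity after restriction to sets of almost full measure, and that the restriction is needed in general \cite[Corollary 1.3 and Proposition 4.3]{BH26}. The first assertion of Theorem \ref{thm:main} is close in spirit to the uniqueness results for expanding measures in \cite{PV22}.

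\subsection{Geometric weights and uniform inverse branches}
Set $\Jac F:=F^*\omega^k/\omega^k$ and $\Gamma:=\max\log\Jac F>0$. Let $\Mp$ be the set of ergodic invariant probability measures on $J$ whose Lyapunov exponents are all positive. As in \cite{BH24}, the \emph{geometric pressure} is
$$P_{\rm geo}(t):=\sup_{\nu\in\Mp}\Big(h_\nu-t\int\log\Jac F\,d\nu\Big).$$
Here the weight is unbounded. For $k=1$, analyticity is known on a larger range than the one below \cite{PRL11}. For $k\ge2$, we know of no general result allowing critical points in $J$.

\begin{theorem}\label{thm:geo}
The function $P_{\rm geo}$ is real-analytic on the open set
$$\{t\in\R: P_{\rm geo}(t)>b+\Gamma\max(0,-t)\},$$
which contains $0$. For each $t$ in this set, exactly one measure in $\Mp$ attains $P_{\rm geo}(t)$, and it has properties \textup{(a)} and \textup{(b)}.
\end{theorem}

Both theorems come from a uniform form of Pesin theory. A \emph{history} is a sequence $\hat x=(x_j)_{j\in\Z}$ with $F(x_j)=x_{j+1}$. We write $\widehat F$ for the left shift on histories, and $\hat\nu$ for the $\widehat F$-invariant lift of an invariant measure $\nu$.

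\begin{theorem}\label{thm:spr}
For every $s>b$ there are $r_0,\eps,\tau>0$ and $M\ge1$ with the following property. Let $\cG$ be the closed set of histories $\hat x$ such that, for every $n\ge1$, there is a holomorphic inverse branch $g_n$ of $F^n$ on $B(x_0,r_0)$ with $g_n(x_0)=x_{-n}$ and
$$\Lip(g_n)+\Lip\big((\log\Jac F)\circ g_n\big)\le Me^{-\eps n}.$$
Then $\hat\nu(\cG)\ge\tau$ for every ergodic invariant probability measure $\nu$ with $h_\nu\ge s$.
\end{theorem}

The point is that the constants do not depend on $\nu$. This is the analogue for $F$ of the strong positive recurrence introduced for diffeomorphisms by Buzzi, Crovisier and Sarig \cite{BCS25}.

\subsection{Proof strategy}
We start from the regularization argument of Bianchi and He \cite{BH26}. They smooth a measure at a sequence of dynamical scales and test the difference of two consecutive smoothings on an $\omega$-plurisubharmonic function $u$. Only local masses of $\omega+\ddc u$ contribute. These add up to $O(e^{bn})$, and are weighted by the measures of Bowen balls, which are smaller than $e^{-sn}$ with $s>b$.

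Their kernels are transported by the inverse branches of Pesin theory, so the constants depend on the measure. We instead pull back a radial function by the orbit map $(\mathrm{id},F,\dots,F^{n-1})$, combining Gromov's graph argument \cite{Gro03} with Demailly's comparison of Lelong numbers \cite{Dem12}. The resulting estimate, Theorem \ref{thm:reg}, needs no inverse branches and is uniform in the measure.

This lets us reverse the order of their argument and use the estimate to construct inverse branches. Applied to a current carrying the postcritical set, it shows that every measure of large entropy gives definite mass to points where this current is small at a definite scale. At such points, the counting method of Briend--Duval and Dinh--Sibony \cite{BrD01,DS10} shows that few branches are obstructed. This proves Theorem \ref{thm:spr}.

We then build one inducing scheme that sees all nearly optimal measures, which forces its return time to have exponential tails. The geometry of the scheme is adapted from the nice sets of \cite{PRL11} and the zooming times of \cite{Pin11}. A second application of the regularization estimate gives (b).

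\subsection*{Organization of the paper}
Background material is in Section \ref{sec:prelim}. We prove the regularization estimate in Section \ref{sec:reg} and Theorem \ref{thm:spr} in Section \ref{sec:spr}. Inducing schemes are constructed in Section \ref{sec:scheme}. Section \ref{sec:appl} contains the remaining proofs and the example showing sharpness.

\section{Preliminaries}\label{sec:prelim}
Birkhoff sums are written $\varphi^{(n)}:=\sum_{j<n}\varphi\circ F^j$. The Bowen ball $B_n(x,\delta)$ consists of the points $y$ with $\dist(F^jx,F^jy)<\delta$ for $0\le j<n$.

\subsection{Lelong ratios}
We take $\ddc=\frac i\pi\partial\bar\partial$ and scale the Fubini--Study distance so that $\PP^k$ has diameter $\pi/2$. Given $x$, choose unitary coordinates with $x=[1:0:\dots:0]$, and let $|y|_x$ be the Euclidean norm of $y$ in the associated affine chart. Then $|y|_x=\tan\dist(x,y)$ and $\omega=\frac12\ddc\log(1+|\cdot|_x^2)$.

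A \emph{current} will always be a positive closed $(1,1)$-current. Its mass is $\|S\|:=\int S\wedge\omega^{k-1}$ on $\PP^k$, and $\|S\|_W:=\int_WS\wedge(\frac12\ddc|z|^2)^{k-1}$ on an open set $W\subset\C^k$. Let $\psi$ be plurisubharmonic with a single pole, with $e^{2\psi}$ smooth and $\{\psi<\log t\}$ relatively compact in its domain. By \cite[Chapter III, \S5]{Dem12},
\begin{equation}\label{eq:jensen}
\int_{\{\psi<\log t\}}S\wedge(\ddc\psi)^{k-1}=t^{2-2k}\int_{\{\psi<\log t\}}S\wedge\big(\tfrac12\ddc e^{2\psi}\big)^{k-1}.
\end{equation}
For $0<r\le1/2$, the \emph{Lelong ratio} of $S$ is
$$\Theta(S,x,r):=\int_{B(x,r)}S\wedge(\ddc\log|\cdot|_x)^{k-1}.$$
It is non-decreasing in $r$ and bounded by a constant times $\|S\|$. If the chart is dilated so that $B(x,r)$ becomes the unit ball, then by \eqref{eq:jensen} it is the mass of $S$ on that ball. If $S=\ddc v$, the mean of $v$ on $\{|\cdot|_x=t\}$ is a convex function of $\log t$ with left derivative $\Theta(S,x,\arctan t)$.

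We write $\BB_t\subset\C^k$ for the ball of radius $t$ about $0$. The next lemma is standard.

\begin{lemma}\label{lem:small}
There are $c_1,C>0$ such that every holomorphic map $g\colon\BB_{1/2}\to\PP^k$ with $\mathsf m:=\|g^*\omega\|_{\BB_{1/2}}\le c_1$ satisfies $\|Dg\|\le C\sqrt{\mathsf m}$ on $\BB_{1/4}$.
\end{lemma}

\begin{proof}
We first show that $\|Dg\|$ is uniformly bounded on $\BB_{1/3}$ if $c_1$ is small. Otherwise there are maps $g_j$ with $\mathsf m_j\to0$ and $\sup_{\BB_{1/3}}\|Dg_j\|\to\infty$. Let $z_j$ maximize $(3/8-|z|)\|Dg_j(z)\|$, and put $\lambda_j:=\|Dg_j(z_j)\|^{-1}$. For large $j$, the derivative of $\zeta\mapsto g_j(z_j+\lambda_j\zeta)$ has norm $1$ at $0$ and at most $2$ on $\BB_2$. So a subsequence has a non-constant limit. But by monotonicity of Lelong ratios, the pull-backs of $\omega$ by these maps have mass at most $8^{2k-2}\mathsf m_j$ on $\BB_1$, a contradiction.

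Hence $g$ maps balls of a fixed radius centred in $\BB_{1/4}$ into fixed-size coordinate balls. The submean inequality for the squared norm of the derivative in these coordinates gives the result.
\end{proof}

\subsection{Inverse branches and measures of large entropy}\label{subsec:measures}
A \emph{branch of order $n$} on a ball $D$ is a holomorphic map $g\colon D\to\PP^k$ with $F^n\circ g=\mathrm{id}$. We write $|g|=n$. Its \emph{truncations} are the branches $g_{(j)}:=F^{n-j}\circ g$, $1\le j\le n$. The image $g(D)$ is a connected component of $F^{-n}(D)$, and distinct branches of the same order have disjoint images. Thus, for every current $S$ on $\PP^k$,
\begin{equation}\label{eq:dom}
\sum_{|g|=n}g^*S\le(F^n)_*S\ \text{ on }D,\qquad \|(F^n)_*S\|=e^{bn}\|S\|;
\end{equation}
see \cite[Section 3, Step 3.1]{BH26}. We shall use four known facts.
\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
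\item An ergodic measure of entropy greater than $b$ belongs to $\Mp$ and gives no mass to proper analytic sets \cite{dT08,Dup12}, \cite[Section 1.7]{DS10}.
\item For $\nu\in\Mp$ we have $0<\int\log\Jac F\,d\nu\le\Gamma$, the integral being twice the sum of the exponents.
\item If $y$ is not a critical value of any iterate of $F$, then $d^{-kn}(F^n)^*\delta_y\to\mu_F$ \cite{BrD01,DS10}.
\item The entropy of an invariant measure of a $C^2$ self-map of a compact manifold is at most its folding entropy minus the sum of its negative exponents \cite{Liu03,LW18}.
\end{enumerate}
To spell out (F4), disintegrate $\nu$ along the fibres of $F$. This gives a Borel function $p\colon\PP^k\to[0,1]$ whose sum over each fibre, without multiplicities, is one. With $p_n:=\prod_{j<n}p\circ F^j$, we have
\begin{equation}\label{eq:disint}
\int\chi\,d\nu=\int\sum_{x\in F^{-n}(y)}p_n(x)\chi(x)\,d\nu(y)\qquad\text{for Borel }\chi\ge0.
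\end{equation}
In other words, $p_n$ is the $\hat\nu$-law of $x_{-n}$ given $x_0$. The folding entropy is $-\int\log p\,d\nu$. Therefore
\begin{equation}\label{eq:fold}
-\int\log p\,d\nu\ge h_\nu\quad\text{and}\quad\int(\log p)^2\,d\nu\le d^k\qquad\text{for }\nu\in\Mp,
\end{equation}
where the second bound follows from \eqref{eq:disint} and $t\log^2t\le1$ on $[0,1]$.

\subsection{Countable full shifts}\label{subsec:shift}
Let $\cA$ be a finite or countable alphabet and $\sigma$ the shift on $\cA^\N$. Suppose that $\Phi\colon\cA^\N\to\R$ varies by at most $C\theta^l$ on each cylinder of length $l\ge1$, where $\theta<1$, and that $\sum_{a\in\cA}\sup_{[a]}e^\Phi<\infty$. We recall the Ruelle--Perron--Frobenius theorem \cite[Chapter 2]{MU03}, \cite{Sar03}.

The operator $\mathcal L_\Phi f(\ba):=\sum_{a}e^{\Phi(a\ba)}f(a\ba)$ acts on bounded $\theta$-H\"older functions with a simple leading eigenvalue $e^{\cP(\Phi)}$ and a spectral gap. The eigenfunction $\varrho$ is bounded away from $0$ and $\infty$. The number $\cP(\Phi)$ is the supremum of $h_m+\int\Phi\,dm$ over the ergodic measures $m$ that use finitely many letters. Set $\Phi_0:=\Phi-\cP(\Phi)+\log\varrho-\log\varrho\circ\sigma$ and $Q:=\mathcal L_{\Phi_0}$, so that $Q1=1$. There is a unique probability measure $m_\Phi$ with $Q^*m_\Phi=m_\Phi$. It is invariant and ergodic, and $m_\Phi[a]\le C\sup_{[a]}e^\Phi$.

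The following consequence goes back to \cite{Led74}; for quantitative versions, compare \cite{Kad15}.

\begin{lemma}\label{lem:pinsker}
Let $m$ be an invariant probability measure for which $\Phi$ is integrable and the partition by the first letter has finite entropy. Then, in total variation norm,
$$\tfrac12\|Q^*m-m\|^2\le\cP(\Phi)-h_m-\int\Phi\,dm,$$
and the right-hand side vanishes if $m=m_\Phi$.
\end{lemma}

\begin{proof}
Let $q_m$ be the conditional $m$-probability of the first letter given all the others. Then $h_m=-\int\log q_m\,dm$, so the right-hand side is $\int(\log q_m-\Phi_0)\,dm$. This is the mean over $\ba$ of the relative entropy of the probability vector $(q_m(a\ba))_a$ with respect to $(e^{\Phi_0(a\ba)})_a$. The mean $\ell^1$-distance between these vectors is $\|Q^*m-m\|$. We conclude by the inequalities of Pinsker and Jensen. For $m=m_\Phi$ the two vectors agree.
\end{proof}

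\section{A regularization estimate without inverse branches}\label{sec:reg}
Fix $0<\delta\le1/2$, and set
\begin{equation}\label{eq:rn}
L:=2\max\{1,\Lip(F)\},\qquad r_n:=\tfrac12\delta^2L^{-2n}.
\end{equation}
Let $\kappa_{x,r}$ be the normalized Lebesgue measure of $B(x,r)$ in the chart centred at $x$. Let $u$ be $\omega$-plurisubharmonic. The convexity of the spherical means of $u+\frac12\log(1+|\cdot|_x^2)$ gives
\begin{equation}\label{eq:consecutive}
\Big|\int u\,d(\kappa_{x,r_n}-\kappa_{x,r_{n+1}})\Big|\le C\,\Theta(\omega+\ddc u,x,r_n)+Cr_n^2.
\end{equation}
So Lelong ratios measure the error between consecutive regularizations. The next result bounds this error on average. It plays the role of Steps 2 and 3 in the proof of \cite[Theorem 3.1]{BH26}.

\begin{theorem}\label{thm:reg}
There is $C>0$, depending only on $F$ and $\delta$, such that
$$\int\Theta(S,x,r_n)\,d\eta(x)\le C\|S\|\,e^{bn}\sup_{y\in\PP^k}\eta(B_n(y,\delta))$$
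for every current $S$ on $\PP^k$, every finite positive measure $\eta$, and every $n\ge1$.
\end{theorem}

\begin{proof}
Set $\omega_n:=\sum_{j<n}(F^j)^*\omega$. Fix $x$, and consider on $B_n(x,\delta)$ the plurisubharmonic functions
$$\psi(y):=\tfrac12\log\sum_{j<n}|F^jy|_{F^jx}^2,\qquad \psi'(y):=\max\big\{\psi(y),\ \tfrac12\log|y|_x+\log\delta\big\}.$$
Their only pole is $x$. Since $t<\tan t\le2t$ for $0<t\le1/2$, the set $\Omega:=\{\psi<\log\delta\}$ is relatively compact in $B_n(x,\delta)$, and
$$\log|y|_x\le\psi(y)\le\log|y|_x+n\log L.$$
The first inequality gives $\psi'=\psi$ wherever $\psi>2\log\delta$, hence near $\partial\Omega$. The second gives $B(x,r_n)\subset\Omega$, and $\psi'=\frac12\log|\cdot|_x+\log\delta$ on this ball. By Stokes' theorem, \eqref{eq:jensen}, and $\ddc e^{2\psi}\le C\omega_n$, we obtain
$$2^{1-k}\Theta(S,x,r_n)\le\int_\Omega S\wedge(\ddc\psi')^{k-1}=\int_\Omega S\wedge(\ddc\psi)^{k-1}\le C\int_{B_n(x,\delta)}S\wedge\omega_n^{k-1}.$$
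Now integrate in $x$. The relation $y\in B_n(x,\delta)$ is symmetric, so Fubini's theorem gives the bound $C\sup_y\eta(B_n(y,\delta))\int S\wedge\omega_n^{k-1}$. The last integral is computed in cohomology and equals $(1+d+\dots+d^{n-1})^{k-1}\|S\|\le e^{bn}\|S\|$.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $\mu$ be a probability measure on $\PP^k$. Suppose that there are $s>b$, $C,c>0$, and Borel sets $E_n$ such that, for all $n\ge1$ and $y\in\PP^k$,
$$\mu(\PP^k\setminus E_n)\le Ce^{-cn}\qquad\text{and}\qquad\mu(E_n\cap B_n(y,\delta))\le Ce^{-sn}.$$
Then $\mu$ has property \textup{(b)} of Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
The measures $\mu_n:=\int\kappa_{x,r_n}\,d\mu(x)$ converge weakly to $\mu$ and satisfy $\mu_n\le CL^{4kn}\omega^k$. Integrate \eqref{eq:consecutive}, using Theorem \ref{thm:reg} on $E_n$ and the boundedness of $\Theta$ elsewhere. This gives $c'>0$ such that $|\int u\,d(\mu_n-\mu_{n+1})|\le Ce^{-c'n}$ for all $\omega$-plurisubharmonic $u$. By the telescoping lemma \cite[Lemma 2.2]{BH26}, an exponential bound on the densities and an exponential decay of these differences imply that the limit $\mu$ has a H\"older continuous super-potential. This is equivalent to (b) by \cite[Theorem 1.1]{DN14}.
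\end{proof}

\section{Uniform inverse branches}\label{sec:spr}

\begin{proof}[Proof of Theorem \ref{thm:spr}]
Choose $b<s_2<s_1<s$, and set
$$\gamma:=\frac{s-s_1}{2},\qquad\eps:=\frac{s_1-s_2}{5},\qquad\tau:=\frac{\gamma^2}{3d^k}.$$
Let $\nu$ be ergodic with $h_\nu\ge s$, and let $p$ be as in Section \ref{subsec:measures}. Every constant below depends only on $F$ and $s$.

\smallskip
\noindent{\bf Step 1. A uniform bound for Bowen balls.}
Let $U:=\{\log\Jac F<-\Gamma k\log d/\gamma\}$. By (F1) and (F2), we have $\nu(U)\,k\log d\le\gamma$. The complement of $U$ is compact and contains no critical point. So there is $0<\delta\le1/2$ such that $F$ is injective on $B(x,2\delta)$ for all $x\notin U$. We use this $\delta$ in \eqref{eq:rn}. Set
$$I:=-\log p-(k\log d)\one_U.$$
By \eqref{eq:fold}, $\int I\,d\nu\ge s_1+\gamma$.

If a ball of radius $\delta$ contains at least two points of a fibre of $F$, then all the points of that fibre in the ball lie in $U$. Hence the sum of $d^{-k\one_U}$ over the part of a fibre lying in such a ball is always at most $1$. By induction,
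$$\sum_{x\in F^{-n}(z)\cap B_n(y,\delta)}\ \prod_{j<n}d^{-k\one_U(F^jx)}\le1\qquad\text{for all }y,z.$$
Where $I^{(n)}\ge s_1n$, the function $p_n$ is at most $e^{-s_1n}$ times this product. So \eqref{eq:disint} gives
\begin{equation}\label{eq:bowen}
\nu\big(B_n(y,\delta)\cap\{I^{(n)}\ge s_1n\}\big)\le e^{-s_1n}\qquad\text{for all }y\text{ and }n\ge1.
\end{equation}

\smallskip
\noindent{\bf Step 2. Histories with large entropy at all past times.}
Let
$$\Lambda:=\Big\{\hat x:\ \sum_{j=1}^nI(x_{-j})\ge s_1n\ \text{ for all }n\ge1\Big\}.$$
By the maximal ergodic theorem for $\widehat F^{-1}$, the integral of $I(x_{-1})-s_1$ over the complement of $\Lambda$ is non-positive. Its integral over $\Lambda$ is therefore at least $\gamma$. Since $I-s_1\le-\log p$, the Cauchy--Schwarz inequality and \eqref{eq:fold} give $\hat\nu(\Lambda)\ge\gamma^2/d^k=3\tau$. Also,
\begin{equation}\label{eq:pn}
p_n(x_{-n})\le e^{-s_1n}\qquad\text{for }\hat x\in\Lambda,\ n\ge0.
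\end{equation}

\smallskip
\noindent{\bf Step 3. The postcritical current.}
The function $u:=\log\Jac F-\Gamma-1\le-1$ satisfies $\ddc u\ge-C_0\omega$ for some $C_0$. As in \cite{DS06}, put $S_1:=C_0\omega+\ddc(-\log(-u))$. This is a current, and outside the critical set
\begin{equation}\label{eq:gradient}
u^{-2}\,du\wedge d^cu\le S_1.
\end{equation}
Let $V$ be the hypersurface of critical values of $F$. Set
$$S_0:=\omega+[V]+S_1,\qquad T:=\sum_{n\ge0}e^{-s_2n}(F^n)_*S_0.$$
Since $s_2>b$, the current $T$ has finite mass. We claim that for every $\kappa>0$ there is $r>0$, independent of $\nu$, such that
\begin{equation}\label{eq:lambdaprime}
\Lambda':=\{\hat x\in\Lambda:\Theta(T,x_0,r)>\kappa\}\quad\text{satisfies}\quad\hat\nu(\Lambda')\le\tau.
\end{equation}

If $\widehat F^n\hat x\in\Lambda$, then $I^{(n)}(x_0)\ge s_1n$. Apply Theorem \ref{thm:reg} to the restriction of $\nu$ to $\{I^{(n)}\ge s_1n\}$. By \eqref{eq:bowen} and Markov's inequality,
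$$\hat\nu(\Lambda'\cap\widehat F^{-n}\Lambda')\le C\kappa^{-1}e^{-(s_1-b)n}\qquad\text{whenever }r\le r_n.$$
Fix an integer $q\ge2/\tau$, then $n_0\ge1$ with $q^2C\kappa^{-1}e^{-(s_1-b)n_0}\le1$, and take $r:=r_{qn_0}$. The measures of the pairwise intersections of the sets $\widehat F^{-jn_0}\Lambda'$, $0\le j<q$, add up to at most $1$. Hence $q\hat\nu(\Lambda')\le2$, which proves the claim.

\smallskip
\noindent{\bf Step 4. Constructing the branches.}
Set $t_n:=\frac12+\frac1{n+2}$. Fix $0<c_0\le c_1$ so small that $c_0e^{-4\eps n}<(t_n-t_{n+1})^{2k-2}$ for all $n\ge0$. One more smallness condition, depending only on $F$, appears in Step 5. Put $\kappa:=\tau c_0(1-e^{-\eps})$, and let $r$ be given by Step 3.

Fix a point $x$ with $\Theta(T,x,r)\le\kappa$, and identify $B(x,r)$ with $\BB_1$ through the dilated chart. Call a branch $g$ of order $n\ge0$ on $\BB_{t_n}$ \emph{light} if
$$\|g^*S_0\|_{\BB_{t_n}}\le c_0e^{-4\eps n},$$
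and \emph{heavy} otherwise. By \eqref{eq:dom}, these masses add up to at most $\kappa e^{s_2n}$. So there are at most $\kappa c_0^{-1}e^{(s_2+4\eps)n}$ heavy branches of order $n$.

If $g$ is light, then $g(\BB_{t_{n+1}})$ does not meet $V$. Otherwise Lelong's inequality would give $g^*[V]$ mass at least $(t_n-t_{n+1})^{2k-2}$. Since $F$ is a covering over $\PP^k\setminus V$, the restriction of $g$ to $\BB_{t_{n+1}}$ lifts through every point of $F^{-1}(g(x))$.

Given a history with $x_0=x$, start from $g_0=\mathrm{id}$. As long as $g_n$ is light, let $g_{n+1}$ be its lift with $g_{n+1}(x)=x_{-n-1}$. The process stops at time $n$ only if $x_{-n}=g(x)$ for a heavy branch $g$ of order $n$. By \eqref{eq:pn}, the conditional probability, given $x_0=x$, that the history lies in $\Lambda$ and the process stops is at most
\begin{equation}\label{eq:stop}
\sum_{n\ge0}\kappa c_0^{-1}e^{(s_2+4\eps-s_1)n}=\tau.
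\end{equation}

\smallskip
\noindent{\bf Step 5. Contraction and distortion.}
Suppose that all $g_n$ are light, and let $n\ge1$. Lemma \ref{lem:small} gives $\|Dg_n\|\le C\sqrt{c_0}\,e^{-2\eps n}$ on $\BB_{1/4}$, with $C$ depending only on $k$. Cover $\PP^k$ by finitely many open sets on which $u=\log|f|^2+w$, with $f$ holomorphic and $w$ of bounded gradient. We take $c_0$ so small that $g_n(\BB_{1/4})$ lies in one of them. As $g_n$ avoids the critical set,
$$u\circ g_n=H_n+w\circ g_n\quad\text{on }\BB_{1/4},\qquad\text{with }H_n\text{ pluriharmonic}.$$

From now on constants may depend on $r$. We have $\Jac g_n\cdot\prod_{j=1}^n(\Jac F)\circ g_j=1$, where $\Jac g_n\le C$ and each of the other factors is at most $e^\Gamma$. Hence $|u\circ g_n|\le Cn$ on $\BB_{1/4}$. By \eqref{eq:gradient} and lightness, the gradient of $u\circ g_n$ has norm at most $Cne^{-2\eps n}$ in $L^2(\BB_{1/4})$. The same then holds for $H_n$. Since $H_n$ is harmonic, we get $\|D(u\circ g_n)\|\le Cne^{-2\eps n}$ on $\BB_{1/8}$.

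Thus the history belongs to $\cG$, with $r_0:=r/8$ and a suitable $M$. By \eqref{eq:lambdaprime} and \eqref{eq:stop}, we conclude that $\hat\nu(\cG)\ge\hat\nu(\Lambda)-2\tau\ge\tau$.
\end{proof}

\section{Inducing schemes}\label{sec:scheme}

\subsection{The scheme of a block}
For a branch $g$ of positive order, set $\ell(g):=\Lip(g)+\Lip((\log\Jac F)\circ g)$, so that $\ell(g\circ h)\le\ell(g)\Lip(h)$. Given $M\ge1$ and $\eps>0$, we say that $g$ is \emph{$(M,\eps)$-controlled} if $\ell(g_{(j)})\le Me^{-\eps j}$ for $1\le j\le|g|$. The composition of an $(M,\eps)$-controlled and an $(M',\eps)$-controlled branch is $(MM',\eps)$-controlled.

Let $D$ be a ball of radius $\rho\le1/8$ that meets $J$, and write $tD$ for the concentric ball of radius $t\rho$. The \emph{block} $\cG(D,M,\eps)$ is the set of histories with $x_0\in D$ such that, for every $n\ge1$, some $(M,\eps)$-controlled branch of order $n$ on $4D$ sends $x_0$ to $x_{-n}$.

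Fix a block, and an integer $N\ge1$ with $Me^{-\eps N/2}\le1/10$. Let $\cZ$ be the set of $(M,\eps/2)$-controlled branches $g$ on $4D$ whose order is a positive multiple of $N$ and which satisfy
$$\Lip(g_{(j)})\le e^{-\eps j/2}\qquad\text{for }j=N,2N,\dots,|g|.$$
This set contains every $(M,\eps)$-controlled branch on $4D$ of order divisible by $N$. It is stable under truncation at multiples of $N$. If $g,h\in\cZ$ and $h(4D)\subset4D$, then $g\circ h\in\cZ$. The last inclusion holds as soon as $h(4D)$ meets $\overline{2D}$, because $h(4D)$ has diameter at most $4\rho/5$.

\begin{lemma}\label{lem:nice}
There is a compact set $K$ with $D\subset K\subset\overline{2D}$ such that $g(K)\subset K$ whenever $g\in\cZ$ and $g(K)\cap K\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $W_j$ be the union of the sets $g(3D)$ with $g\in\cZ$ and $|g|\le jN$. We show by induction that its components have diameter at most $4\rho/5$. The set $W_0$ is empty. Let $Y$ be a component of $W_j$, and let $g$ have the least order $n$ among the branches contributing to $Y$. Then $F^n(Y)$ is a connected subset of $3D\cup W_{j-1}$ containing $3D$. By induction it lies in $4D$. Hence $Y\subset g(4D)$, which gives the bound.

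The same bound holds for the components of the open set $W:=\bigcup_jW_j$. Let $K$ be obtained from $\overline{2D}$ by removing the components of $W$ that meet $\partial(2D)$. It is compact and contains $D$. Every component of $W$ that meets $K$ is contained in $K$, and $g(K)$ lies in a single component.
\end{proof}

Let $\cW$ be the semigroup of all $g\in\cZ$ with $g(K)\subset K$. Let $\cA$ be the set of its elements that are not compositions of two elements of $\cW$. Let $\widehat K$ be the set of histories with $x_0\in K$ such that, for every positive multiple $n$ of $N$, some $g\in\cZ$ of order $n$ sends $x_0$ to $x_{-n}$. It is closed and contains the block. For a sequence $\ba=(a_i)$ of elements of $\cA$, set
$$R(\ba):=|a_0|,\qquad\pi(\ba):=\lim_{l\to\infty}a_0\circ\dots\circ a_l(y)\qquad(y\in K).$$
The limit does not depend on $y$. Taking $y\in D\cap J$ shows that it lies in $K\cap J$.

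\begin{lemma}\label{lem:coding}
Associate with $\ba\in\cA^\Z$ the history with $x_0=\pi(\ba)$ whose past follows the branches $a_{-1},a_{-2},\dots$ This is a Borel bijection onto the set of points of $\widehat K$ that return to $\widehat K$ infinitely often under both $\widehat F^N$ and $\widehat F^{-N}$. It conjugates $\sigma$ to the first return map of $\widehat F^N$, and the return time is $R/N$.
\end{lemma}

\begin{proof}
Let $\hat x\in\widehat K$, and let $n$ be a positive multiple of $N$. Then $\widehat F^n\hat x\in\widehat K$ if and only if $x_n\in K$ and $x_0=g(x_n)$ for some $g\in\cW$ of order $n$. Indeed, one direction is Lemma \ref{lem:nice}, and the other follows from the stability of $\cZ$ under truncation and composition.

This branch $g$ is determined by $\hat x$ and $n$. Applying the equivalence at intermediate times, we see that $g$ factors in $\cW$ exactly when there is an earlier return. So the branches between consecutive returns form a sequence in $\cA^\Z$. This construction is inverse to the one in the statement, since the branches contract.
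\end{proof}

We call $(N,K,\cA)$ the \emph{scheme} of the block. We identify invariant measures on $\cA^\Z$ and on $\cA^\N$. Let $m$ be an ergodic one with $\bar R:=\int R\,dm<\infty$. By Lemma \ref{lem:coding}, it is the normalized restriction to $\widehat K$ of a unique $\widehat F^N$-ergodic probability measure $\hat\nu'_m$. Every $\widehat F^N$-ergodic probability measure charging $\widehat K$ arises in this way. The measure $\hat\nu_m'$ is an $\widehat F^N$-ergodic component of the lift of the ergodic measure
$$\nu_m:=\frac1{\bar R}\int\sum_{j<R(\ba)}\delta_{F^j\pi(\ba)}\,dm(\ba).$$
We have $\nu_m\in\Mp$, since the branches in $\cZ$ contract at rate $\eps/2$. The formulas of Kac and Abramov read
\begin{equation}\label{eq:kac}
\hat\nu'_m(\widehat K)=N/\bar R,\qquad h_{\nu_m}=h_m/\bar R.
\end{equation}
There are at most $d^{kn}$ letters of order $n$, so the partition by the first letter has finite $m$-entropy.

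\subsection{Maximizing sequences}
From now on a \emph{weight} is a function $\varphi=\phi-t\log\Jac F$, with $\phi$ H\"older continuous and $t\in\R$. Set
$$P^+(\varphi):=\sup_{\nu\in\Mp}\Big(h_\nu+\int\varphi\,d\nu\Big),$$
which is finite by (F2). A measure in $\Mp$ attaining this value is a \emph{maximizer}. A sequence in $\Mp$ along which this value is approached is \emph{maximizing}.

Given a scheme, define $\Phi(\ba):=\varphi^{(R(\ba))}(\pi(\ba))-P^+(\varphi)R(\ba)$. Let $\alpha$ be a H\"older exponent of $\phi$. Since the letters are uniformly controlled,
\begin{equation}\label{eq:dist}
|\Phi(\ba)-\Phi(\ba')|\le C\dist(\pi(\sigma\ba),\pi(\sigma\ba'))^\alpha\qquad\text{if }a_0=a_0'.
\end{equation}
So $\Phi$ varies by at most $C10^{-\alpha l}$ on cylinders of length $l\ge1$. Moreover $|\Phi|\le CR$, because $0\le(\log\Jac F^{|a|})\circ a\le\Gamma|a|$ for $a\in\cA$. For $m$ as above, \eqref{eq:kac} gives
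\begin{equation}\label{eq:free}
h_m+\int\Phi\,dm=\bar R\,\Big(h_{\nu_m}+\int\varphi\,d\nu_m-P^+(\varphi)\Big)\le0.
\end{equation}
For a finite non-empty set $\cA'\subset\cA$, the Bernoulli measure $m$ with probabilities proportional to $\sup_{[a]}e^\Phi$, $a\in\cA'$, satisfies
\begin{equation}\label{eq:bernoulli}
h_m+\int\Phi\,dm\ge\log\sum_{a\in\cA'}\sup_{[a]}e^\Phi-C.
\end{equation}
It follows that $\sum_{a\in\cA}\sup_{[a]}e^\Phi<\infty$. Thus Section \ref{subsec:shift} applies, and $\cP(\Phi)\le0$.

\begin{lemma}\label{lem:max}
Let $(\nu_j)$ be maximizing for $\varphi$, with $\inf_j\hat\nu_j(\widehat K)>0$. Then $\cP(\Phi)=0$, and $\liminf_j\hat\nu_j(E)>0$ for every cylinder $E=[a_0\dots a_{l-1}]\subset\widehat K$. If a maximizer $\nu$ satisfies $\hat\nu(\widehat K)>0$, then $\nu=\nu_{m_\Phi}$.
\end{lemma}

\begin{proof}
Some $\widehat F^N$-ergodic component of $\hat\nu_j$ gives $\widehat K$ mass at least $\hat\nu_j(\widehat K)$. Hence $\nu_j=\nu_{m_j}$, where $\bar R_j=\int R\,dm_j$ is bounded. By \eqref{eq:free}, $h_{m_j}+\int\Phi\,dm_j\to0$. Lemma \ref{lem:pinsker} now gives $\cP(\Phi)=0$ and $\|Q^*m_j-m_j\|\to0$. We have
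$$\bar R_j\,\hat\nu_j(E)\ge m_j(E)\ge\inf Q^l\one_E-l\,\|Q^*m_j-m_j\|,$$
and $\inf Q^l\one_E>0$. For a maximizer the same argument gives $Q^*m=m$, so $m=m_\Phi$.
\end{proof}

\subsection{Reduction to a single block}

\begin{lemma}\label{lem:link}
Suppose that $\hat\nu(\cG(D,M,\eps))>0$ for an ergodic measure $\nu$ with $h_\nu>b$. Let $D'$ be a ball meeting $J$. Then there are branches $v_1,v_2\colon4D\to D'$ with $|v_2|=|v_1|+1$ and $\Lip(v_i)\le1/2$, all of whose truncations have finite $\ell$.
\end{lemma}

\begin{proof}
By (F1), some $y\in\supp\nu$ is not a critical value of any iterate. By (F3), it has a preimage in $D'$ under every large iterate. So there are branches $h_1,h_2$ of consecutive orders, with values in $D'$, defined near the closure of a ball $O$ centred at $y$. For almost every history in the block, the points $x_{-n}$ accumulate at $y$. The corresponding branches therefore satisfy $g_n(4D)\subset O$ for arbitrarily large $n$. Take $v_i:=h_i\circ g_n$ for such an $n$.
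\end{proof}

\begin{proposition}\label{prop:single}
For every $s>b$ there is a block $\cG_*$ with the following property. Let $(\nu_j)$ be a maximizing sequence for some weight, with $h_{\nu_j}\ge s$. Let $N\ge1$, and let $\hat\nu_j'$ be any $\widehat F^N$-ergodic component of $\hat\nu_j$. Then $\liminf_j\hat\nu'_j(\cG_*)>0$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:spr} and cover $J$ by finitely many balls of radius $r_0/5$. We get finitely many blocks $\cG(D_i,M,\eps)$ and $\tau'>0$ such that the lift of each ergodic measure of entropy at least $s$ gives mass at least $\tau'$ to one of them. Discard the blocks charged by no such lift, and let $D_*$ be one of the remaining balls.

\smallskip
\noindent{\bf Step 1. Definition of $\cG_*$.}
Fix $i$. Lemma \ref{lem:link} gives a branch $v_0\colon4D_*\to D_i$ and branches $v_1,v_2\colon4D_i\to D_*$ of consecutive orders. Set $w_1:=v_0\circ v_1$ and $w_2:=v_0\circ v_2$. These map $4D_i$ into $D_i$ with Lipschitz constant at most $1/4$. So there are $M_i\ge M$ and $0<\eps_i\le\eps$ such that all finite compositions of $w_1,w_2$ are $(M_i,\eps_i)$-controlled. Let $(N_i,K_i,\cA_i)$ be the scheme of $\cG(D_i,M_i,\eps_i)$.

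A composition $g=w_{j_1}\circ\dots\circ w_{j_l}$ of order divisible by $N_i$ belongs to the semigroup of this scheme. It thus defines a cylinder $E_g\subset\widehat K_i$. For $\hat x\in E_g$, consider a time
\begin{equation}\label{eq:times}
n=|w_{j_1}|+\dots+|w_{j_e}|+|v_0|,\qquad0\le e<l.
\end{equation}
Then $x_n\in D_*$. The past of $x_n$ follows branches $h\circ(w_{j_1}\circ\dots\circ w_{j_e})\circ v_0$ on $4D_*$, where $h$ is $(M_i,\eps_i/2)$-controlled. These branches are controlled with constants independent of $g$, $e$ and $\hat x$. Taking the worst constants over $i$, we obtain a block $\cG_*=\cG(D_*,M_*,\eps_*)$ with $\widehat F^n(E_g)\subset\cG_*$ for all $i$, $g$, and $n$ as in \eqref{eq:times}. It depends only on $F$ and $s$.

\smallskip
\noindent{\bf Step 2. The lower bound.}
After splitting the sequence into finitely many subsequences, we may assume that $\hat\nu_j(\widehat K_i)\ge\tau'$ for a fixed $i$. Take $g:=(w_2\circ w_1^{N-1})^{NN_i}$. By Lemma \ref{lem:max}, $\liminf_j\hat\nu_j(E_g)>0$. The order of $w_2\circ w_1^{N-1}$ is congruent to $1$ modulo $N$. So the times \eqref{eq:times} contain a complete system of residues $n_1,\dots,n_N$ modulo $N$. Therefore
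\[
\hat\nu_j(E_g)=\frac1N\sum_{e=1}^N\hat\nu'_j(\widehat F^{n_e}E_g)\le\hat\nu_j'(\cG_*).\qedhere
\]
\end{proof}

\section{Applications to equilibrium states}\label{sec:appl}

\subsection{Weights with an entropy gap}
A weight $\varphi$ has a \emph{gap at level $s$} if
$$\sup\Big\{h_\nu+\int\varphi\,d\nu:\ \nu\in\Mp,\ h_\nu\le s\Big\}<P^+(\varphi).$$

\begin{theorem}\label{thm:general}
A weight $\varphi$ has at most one maximizer of entropy greater than $b$. If $\varphi$ has a gap at some level $s>b$, then it has exactly one maximizer, which has properties \textup{(a)} and \textup{(b)}. In this case $z\mapsto P^+(\varphi+\sum z_i\varphi_i)$ is real-analytic near $0$ for all weights $\varphi_1,\dots,\varphi_l$.
\end{theorem}

\begin{proof}
For $s>b$, let $(N,K,\cA)$ be the scheme of the block $\cG_*$ of Proposition \ref{prop:single}.

\smallskip
\noindent{\bf Step 1. Uniqueness.}
By Proposition \ref{prop:single}, applied to a constant sequence, the lift of a maximizer of entropy at least $s$ charges $\cG_*\subset\widehat K$. By Lemma \ref{lem:max}, this maximizer is $\nu_{m_\Phi}$. As $s>b$ is arbitrary, the first assertion follows.

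Assume from now on that there is a gap at level $s$. Then every maximizing sequence eventually has entropy greater than $s$. In particular there is at most one maximizer. Also, $\cP(\Phi)=0$ by Proposition \ref{prop:single} and Lemma \ref{lem:max}.

\smallskip
\noindent{\bf Step 2. Exponential tails and existence.}
We claim that there are $C,c>0$ with
\begin{equation}\label{eq:tail}
Z_n:=\sum_{a\in\cA,\ |a|=n}\sup_{[a]}e^\Phi\le Ce^{-cn}.
\end{equation}
Otherwise $\log Z_n\ge-o(n)$ along a sequence of integers $n\to\infty$. Let $m_n$ be the Bernoulli measure in \eqref{eq:bernoulli} for the letters of order $n$. By \eqref{eq:free}, the sequence $(\nu_{m_n})$ is maximizing. But \eqref{eq:kac} gives $\hat\nu'_{m_n}(\cG_*)\le N/n\to0$, contradicting Proposition \ref{prop:single}.

Hence $m_\Phi\{R=n\}\le Ce^{-cn}$, and $\mu:=\nu_{m_\Phi}$ is well defined. It is a maximizer, by Lemma \ref{lem:pinsker} and \eqref{eq:free}.

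\smallskip
\noindent{\bf Step 3. Analyticity.}
Set $\varphi_z:=\varphi+\sum z_i\varphi_i$. By (F2), the integrals $\int\varphi_i\,d\nu$ are bounded on $\Mp$. So $z\mapsto P^+(\varphi_z)$ is continuous, and $\varphi_z$ has a gap at level $s$ for small real $z$. Put
$$\Phi_{z,\zeta}:=\Phi+\sum_iz_i\,\varphi_i^{(R)}\circ\pi-\zeta R.$$
The scheme does not depend on the weight. So Step 1 gives $\cP(\Phi_{z,\zeta})=0$ for $\zeta=P^+(\varphi_z)-P^+(\varphi)$.

For small complex $(z,\zeta)$, the term of $\mathcal L_{\Phi_{z,\zeta}}$ indexed by $a$ is an operator of norm at most $Ce^{C(|z|+|\zeta|)|a|}\sup_{[a]}e^\Phi$ on a fixed H\"older space. By \eqref{eq:tail}, the operator $\mathcal L_{\Phi_{z,\zeta}}$ is holomorphic in $(z,\zeta)$ near $0$. So is its simple leading eigenvalue, which equals $e^{\cP(\Phi_{z,\zeta})}$ for real parameters. Its derivative in $\zeta$ at $0$ is $-\int R\,dm_\Phi\ne0$. The implicit function theorem gives the analyticity of $P^+(\varphi_z)$.

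\smallskip
\noindent{\bf Step 4. Property (a).}
Let $q$ be the greatest common divisor of the orders of the letters, and $G:=F^q$. The $G$-ergodic components of $\mu$ are maximizers for $G$ and the weight $\varphi^{(q)}$, of entropy greater than $qb=(k-1)\log d^q$. By Step 1 applied to $G$, they coincide. So $\mu$ is $G$-ergodic.

Consider the tower of height $R/q$ over $(\cA^\N,m_\Phi)$. The map $(\ba,j)\mapsto G^j\pi(\ba)$ semiconjugates the tower map to $G$. It sends the invariant probability measure of the tower to a $G$-invariant one bounded by $q\mu$, hence to $\mu$. Two points with the same itinerary during $j$ steps of the tower map have images at distance at most $Ce^{-\eps_*qj/2}$. The Jacobian $e^{-\Phi}$ of the reference measure $\varrho^{-1}m_\Phi$ satisfies \eqref{eq:dist}.

Thus $(G,\mu)$ is modelled by an aperiodic Young tower with exponential tails. By \cite[Theorems 3 and 4]{You99}, correlations between H\"older and bounded observables decay exponentially, and the central limit theorem holds. Both statements pass from $G$ to $F$, by considering $\psi\circ F^j$ for $0\le j<q$ and the observable $\chi^{(q)}$.

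\smallskip
\noindent{\bf Step 5. Property (b).}
We apply Corollary \ref{cor:criterion} to $G$; in this step Bowen balls refer to $G$. Fix $s'$ with $qb<s'<qh_\mu$. For a finite non-empty set $Y\subset\PP^k$, put
$$\Delta_{n,Y}(x):=\min_{y\in Y}\sum_{j<n}\dist(G^jx,G^jy).$$
This is a function of $(x,Gx,\dots,G^{n-1}x)$ that is $1$-Lipschitz in each variable. For all such functions, the concentration inequality for Young towers with exponential tails \cite{CG12} gives, with a uniform constant $C$,
\begin{equation}\label{eq:conc}
\mu\Big\{\Big|\Delta_{n,Y}-\int\Delta_{n,Y}\,d\mu\Big|\ge t\Big\}\le2e^{-t^2/(Cn)}\qquad(t>0).
\end{equation}

There is $c_2>0$ such that $\int\Delta_{n,Y}\,d\mu\ge c_2n$ whenever $n$ is large and $\#Y\le e^{s'n}$. This is Katok's argument \cite{Kat80}. Take a finite partition with $\mu$-null boundary and entropy rate greater than $s'$. Given $\theta>0$, choose $\beta>0$ so that the $\beta$-neighbourhood of the boundary has measure less than $\theta$. Suppose that $x$ visits this neighbourhood at most $\theta n$ times before time $n$, and that $\Delta_{n,Y}(x)\le\theta\beta n$. Then its itinerary differs from that of a point of $Y$ in at most $2\theta n$ places. For small $\theta$, the theorems of Birkhoff and Shannon--McMillan--Breiman give $\mu\{\Delta_{n,Y}\le\theta\beta n\}\to0$, uniformly in $Y$. So we may take $c_2:=\theta\beta/2$.

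Let $\delta:=\min\{c_2/8,1/2\}$ and $E_n:=\{x:\mu(B_n(x,2\delta))\le e^{-s'n}\}$. Then $\mu(E_n\cap B_n(y,\delta))\le e^{-s'n}$ for all $y$. If $E_n\ne\PP^k$, let $Y$ be a maximal subset of $\PP^k\setminus E_n$ for which the balls $B_n(y,2\delta)$, $y\in Y$, are disjoint. Then $\#Y\le e^{s'n}$, and $\Delta_{n,Y}\le4\delta n\le c_2n/2$ outside $E_n$. By \eqref{eq:conc}, the measure $\mu(\PP^k\setminus E_n)$ decays exponentially. Corollary \ref{cor:criterion} gives (b).
\end{proof}

\subsection{H\"older continuous and geometric weights}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\phi$ has an ergodic equilibrium state of entropy greater than $b$, then by (F1) we have $P^+(\phi)=P(\phi)$, and this state is a maximizer. So the first assertion follows from Theorem \ref{thm:general}.

Suppose that all equilibrium states have entropy greater than $b$. They form a compact set, on which $h_\nu=P(\phi)-\int\phi\,d\nu$ is continuous. Hence there is $s>b$ such that all of them have entropy greater than $s$. Their ergodic components are again equilibrium states, so $P^+(\phi)=P(\phi)$.

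By upper semicontinuity of entropy, every limit point of a maximizing sequence $(\nu_j)$ is an equilibrium state. Since $h_{\nu_j}=P(\phi)-\int\phi\,d\nu_j+o(1)$, we get $h_{\nu_j}>s$ for large $j$. Thus $\phi$ has a gap at level $s$. Theorem \ref{thm:general} and ergodic decomposition give uniqueness, (a) and (b).

In the same way, equilibrium states of weights converging uniformly to $\phi$ eventually have entropy greater than $s$. So $P=P^+$ on H\"older weights uniformly close to $\phi$, and (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Every equilibrium state has entropy at least $P(\phi)-\max\phi$. For the last assertion, use $P(\phi)\ge k\log d+\min\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
By (F2), $P_{\rm geo}$ is continuous, and $P_{\rm geo}(0)=k\log d>b$. If $\nu\in\Mp$ has entropy at most $s$, then (F2) gives
$$h_\nu-t\int\log\Jac F\,d\nu\le s+\Gamma\max(0,-t).$$
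So, for $t$ in the given set, the weight $-t\log\Jac F$ has a gap at every level $s>b$ close to $b$. Apply Theorem \ref{thm:general}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} and Corollary \ref{cor:main} hold, with the same proofs, if pressure and equilibrium states are defined using only the measures supported on $J$, as in \cite{UZ13}.
\end{remark}

\subsection{Sharpness of the entropy level}

\begin{proposition}\label{prop:sharp}
Let $F=[z_0^d:\dots:z_k^d]$. There is a smooth weight $\phi$ with $\max\phi-\min\phi=\log d$ and $P(\phi)=\max\phi+b$ that has two distinct ergodic equilibrium states. Moreover, $t\mapsto P(t\phi)$ is not differentiable at $t=1$.
\end{proposition}

\begin{proof}
The hyperplane $H=\{z_0=0\}$ is invariant and disjoint from the torus $J$. It carries an ergodic measure $\mu_H$ of entropy $b$. Choose a smooth $\phi$ with $0\le\phi\le\log d$, equal to $0$ on $J$ and to $\log d$ on $H$. By (F1), an ergodic measure either is supported on $J$ or has entropy at most $b$. Testing with $\mu_F$ and $\mu_H$, we obtain
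$$P(t\phi)=b+\max\{1,t\}\log d\qquad\text{for }t\ge0.$$
Both measures are equilibrium states when $t=1$.
\end{proof}

\end{document}
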